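\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Proj}{\mathbf{P}}
\newcommand{\MUb}{\overline{MU}{}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\dlog}{\operatorname{dlog}}

\begin{document}

\title[The range of the cobordism cycle map]{The Range of the Cobordism Cycle Map for a Classifying Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

For a complex linear algebraic group $G$, Totaro \cite{Totaro} defined the Chow ring $CH^*BG$ and a cycle map
$$\cl^i: CH^iBG\to (MU^*BG\otimes_{MU^*}\Z)^{2i}.$$
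He proved that it is an isomorphism for the symmetric groups and many classical groups, and he conjectured the same at each prime $p$ where $MU^*BG$ lives in even degrees. For arbitrary $G$ he proved two things. The map is bijective for $i\leq 2$. It is surjective after inverting $(i-1)!$, and hence $p$-locally surjective for $i\leq p$.

We determine how far these two statements extend. The main result is that the first one cannot be extended at all: for every prime $p\geq 5$, there is a finite $p$-group for which $\cl^3$ is not injective. So no finite set of primes can be inverted to make $\cl^3$ an isomorphism for all groups. The second statement extends by one step. For every group and every prime $p$, the map $\cl^i$ is $p$-locally surjective for $i\leq p+1$, and for $p\geq 5$ this fails when $i=p+2$. In particular, $\cl^3$ is always surjective.

Two questions are left open. We do not know whether these ranges are sharp at the primes 2 and 3. Also, Totaro's conjecture itself is not decided here, because we do not claim that our examples have cobordism only in even degrees.

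Totaro found codimension 3 cycles on classifying spaces which are nonzero but have zero cohomology class \cite{TotaroMU}; see \cite{TotaroBook} and Kameko \cite{Kameko} for related examples modulo $p$. Totaro detects his cycles by complex cobordism, so a different invariant is needed for ours. Soul\'e and Voisin \cite{SV} constructed torsion cycles on projective varieties which cobordism does not see. Their method uses very general members of a family of varieties, and a classifying space does not move in such a family.

The invariant we use is unramified cohomology in degree 4. Its relation to codimension 3 cycles is due to Kahn \cite{Kahn} and Voisin \cite{Voisin}. Our groups are central extensions of the kind used by Saltman, Bogomolov, and Peyre for Noether's problem \cite{Saltman}, \cite{Bogomolov}, \cite{Peyre}, and we check that classes are unramified in the manner of Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. We prove that they are nonzero by reducing differential forms modulo $p$, an idea of Bloch--Kato \cite{BK} and Bloch--Esnault \cite{BE}. An unramified class comes from a smooth projective variety, and in our examples that variety has such small dimension that cobordism sees no more of a codimension 3 cycle than cohomology does. The example in codimension $p+2$ is suggested by Totaro's theorem that unramified cohomology makes the Chow groups of $BG$ grow under field extension \cite{TotaroMotive}.

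Section \ref{range} states the results. Section \ref{adams} collects what we need about the Adams summand of connective $K$-theory, and section \ref{surj} proves surjectivity. Sections \ref{groups} to \ref{padic} construct the groups and their unramified classes. Sections \ref{three} and \ref{ptwo} turn these classes into failures of injectivity and surjectivity, and section \ref{finite} passes to a finite group.

\tableofcontents

\section{The range of the cycle map}
\label{range}

Write $\MUb^*X=MU^*X\otimes_{MU^*}\Z$, the tensor product being completed as in \cite{Totaro} when $X=BG$. A subscript $(p)$ denotes localization at $p$.

\begin{theorem}
\label{positive}
Let $G$ be a complex linear algebraic group and $p$ any prime. Then
$$\cl^i:(CH^iBG)_{(p)}\to (\MUb^{2i}BG)_{(p)}$$
is surjective for $i\leq p+1$. In particular, $CH^3BG\to \MUb^6BG$ is surjective.
\end{theorem}

\begin{theorem}
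\label{negative}
For every prime $p\geq 5$, there is a finite $p$-group $G$ of nilpotence class $2$ such that this map is not injective for any $i\geq 3$ and not surjective for any $i\geq p+2$.
\end{theorem}

Together with Totaro's theorem for $i\leq 2$, these give the exact ranges.

\begin{corollary}
Let $p\geq 5$. The map $\cl^i$ is $p$-locally injective for all $G$ if and only if $i\leq 2$. It is $p$-locally surjective for all $G$ if and only if $i\leq p+1$.
\end{corollary}

An \emph{approximation} to $BG$ is a smooth quasi-projective variety $X=(V-S)/G$, where $V$ is a representation, $G$ acts freely outside the closed subset $S$, and the codimension of $S$ is large compared to the degrees under discussion. We use the following known facts.

\begin{enumerate}
\item The group $MU^*BG=\varprojlim MU^*X$ maps onto $\MUb^*BG=\varprojlim \MUb^*X$ \cite[section 2]{Totaro}.
\item The group $K_0X$ is generated by representations of $G$. In both $CH^iBG$ and $\MUb^{2i}BG$, the subgroup generated by the Chern classes $c_i$ of representations contains $(i-1)!$ times the whole group. For $i\leq 2$, $CH^iBG$ injects into $H^{2i}(BG,\Z)$ \cite[section 3]{Totaro}. Since the representation ring $R(G)$ is a finitely generated ring, $K_0X$ and these Chern subgroups are finitely generated.
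\item The map $CH^*BG\otimes\Q\to H^*(BG,\Q)$ is an isomorphism \cite[Chapter 2]{TotaroBook}.
\item On smooth varieties, $\cl$ is induced by the map $\Omega^i\to MU^{2i}$ from algebraic cobordism. It commutes with pullbacks and projective pushforwards \cite{TotaroMU}, \cite{LM}.
\end{enumerate}

We fix compatible roots of unity in $\C$ and omit Tate twists with finite coefficients. For a field $F\supset\C$, write $(f_1,\ldots,f_n)_m\in H^n(F,\Z/m)$ for the Galois symbol. The norm residue theorem \cite{Voevodsky} says that $K_n^M(F)/m\cong H^n(F,\Z/m)$. It implies that this group injects into $H^n(F,\Q/\Z)$. It also implies that, for $X$ smooth, the map from motivic cohomology $H^{a,b}(X,\Z/m)$ to $H^a(X,\Z/m)$ is bijective for $a\leq b$ and injective for $a=b+1$. We say that a class vanishes \emph{generically} if it vanishes on a dense Zariski open set.

\section{The Adams summand}
\label{adams}

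Fix a prime $p$. Brown--Peterson cohomology has coefficients $BP^*=\Z_{(p)}[v_1,v_2,\ldots]$, with the Hazewinkel generators $v_n$ in degree $-2(p^n-1)$. For a finite complex $X$ we have $(\MUb^*X)_{(p)}=BP^*X\otimes_{BP^*}\Z_{(p)}$. Let $\ell=BP\langle 1\rangle$, with coefficients $\Z_{(p)}[v_1]$, and let $L=v_1^{-1}\ell$. There is a long exact sequence
\begin{equation}
\label{les}
H^{n-2p+1}(X,\Z_{(p)})\xrightarrow{\partial}\ell^nX\xrightarrow{v_1}\ell^{n-2p+2}X\to H^{n-2p+2}(X,\Z_{(p)}).
\end{equation}
Let $D$ be the composite of $\partial$ with the map from $\ell$ to cohomology. It is a unit multiple of $\beta P^1$, where $\beta$ is the integral Bockstein, and it commutes with pushforward along proper maps of complex manifolds.

For a smooth variety $X$, there are motivic groups $\ell^{a,b}X$ and $L^{a,b}X$ which map to $\ell^aX$ and $L^aX$. They have the following properties \cite{Hoyois}, \cite{LT}, \cite{NSO}. There is a motivic sequence \eqref{les}, compatible with the topological one, in which $v_1$ lowers the weight by $p-1$. The maps $(\Omega^iX)_{(p)}\to \ell^{2i,i}X\to (CH^iX)_{(p)}$ are surjective. Finally, $L^{2i,i}X$ is a natural direct summand of $(K_0X)_{(p)}$, compatibly with the summand $L^{2i}X$ of $(K^0X)_{(p)}$.

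The next lemma is a standard consequence of Wilson's splitting theorem; compare \cite[section 2]{TotaroMU}.

\begin{lemma}
\label{wilson}
Let $X$ be a finite complex and $k\leq 2p+2$. An element of $BP^kX$ which maps to zero in $\ell^kX$ maps to zero in $(\MUb^kX)_{(p)}$.
\end{lemma}

\begin{proof}
Wilson proved that $BP^jX\to BP\langle n\rangle^jX$ is surjective for $j\leq 2(1+p+\cdots+p^n)$ \cite{Wilson}. Suppose that $x\in BP^kX$ vanishes in $BP\langle n-1\rangle^kX$, where $n\geq 2$. Its image in $BP\langle n\rangle^kX$ is $v_ny$, and the degree $k+2p^n-2$ of $y$ is in Wilson's range. After subtracting $v_n$ times a lift of $y$, we can assume that $x$ vanishes in $BP\langle n\rangle^kX$. For large $n$ this forces $x=0$.
\end{proof}

\begin{lemma}
\label{small}
Let $Y$ be a simply connected smooth projective variety of dimension $d\leq p^2+p+2$. Then $BP^{2p+4}Y\to \ell^{2p+4}Y$ is surjective, and $(\MUb^6Y)_{(p)}\to H^6(Y,\Z_{(p)})$ is injective.
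\end{lemma}

\begin{proof}
The homotopy groups of the fiber of $BP\to\ell$ are free $\Z_{(p)}$-modules in even degrees at least $2p^2-2$. So the obstructions to lifting a class in $\ell^{2p+4}Y$ lie in cohomology groups of odd degree at least $2p^2+2p+3\geq 2d-1$. These vanish, since $H^{2d-1}(Y,\Z)=H_1(Y,\Z)=0$.

Now let $x\in BP^6Y$ have zero cohomology class. By \eqref{les}, its image in $\ell^6Y$ is $v_1u$ with $u\in\ell^{2p+4}Y$. Lift $u$ to $\tilde u\in BP^{2p+4}Y$ and apply Lemma \ref{wilson} to $x-v_1\tilde u$.
\end{proof}

\section{Surjectivity in codimension at most $p+1$}
\label{surj}

\begin{lemma}
\label{fg}
For $i\leq p+1$, the $\Z_{(p)}$-module $(CH^iBG)_{(p)}$ is finitely generated.
\end{lemma}

\begin{proof}
Let $X$ be an approximation. The kernel of $v_1$ on $\ell^{2j,j}X$ is $\partial H^{2n-1,n}(X,\Z_{(p)})$, where $n=j-p+1$. This is zero for $n\leq 0$. It is also zero for $n=1$, because a unit on $X$ defines a class in $\ell^{1,1}X$. So the kernel of $\ell^{2i,i}X\to L^{2i,i}X$ is a quotient of $H^{3,2}(X,\Z_{(p)})$. The latter group is finite modulo $p$, since $H^{3,2}(X,\Z/p)$ injects into $H^3(X,\Z/p)$. As $L^{2i,i}X$ is finitely generated, $CH^i(X)/p$ is finite. The lemma now follows from fact (2).
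\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
Let $x\in MU^{2i}BG$ with $1\leq i\leq p+1$, and fix an approximation $X$. Call a class in $\ell^{2j}X$ algebraic if it comes from $\ell^{2j,j}X$. We first show that the image of $x$ in $\ell^{2i}X$ is algebraic.

The Atiyah--Segal theorem identifies the pro-ring $\{K^0X\}$ with the system of quotients of $R(G)$ by powers of the augmentation ideal \cite{AS}. Since $x$ is defined on all approximations, its image in $L^{2i}X\subset (K^0X)_{(p)}$ comes from $R(G)_{(p)}$, and hence from $L^{2i,i}X$. So $v_1^mx$ is algebraic for some $m\geq 0$.

Suppose that $m\geq 1$. Then $v_1^mx$ comes from some $\xi\in\ell^{2j,j}X$, with $j=i-m(p-1)\leq 2$. The image of $\xi$ in $(CH^jX)_{(p)}$ has zero cohomology class, so it is zero by fact (2). Thus $\xi=v_1\xi'$, and
$$v_1^{m-1}x-\xi'=\partial\theta\quad\text{for some }\theta\in H^{2j-1}(X,\Z_{(p)}).$$
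If $j\leq 1$, then $\theta=0$. If $j=2$, then $\theta$ is torsion by fact (3), so it is the Bockstein of a class in $H^2(X,\Z/p^r)=H^{2,2}(X,\Z/p^r)$ for some $r$. Hence $\theta$ comes from $H^{3,2}(X,\Z_{(p)})$, and $\partial\theta$ is algebraic. In both cases $v_1^{m-1}x$ is algebraic. By induction, $x$ is algebraic in $\ell^{2i}X$.

Lift to $(\Omega^iX)_{(p)}$ and apply Lemma \ref{wilson}. We find that the set of $z\in (CH^iBG)_{(p)}$ with $\cl(z)=x$ in $(\MUb^{2i}X)_{(p)}$ is nonempty. Two elements of this set differ by a torsion element, by fact (3), so the set is finite by Lemma \ref{fg}. These sets decrease as $X$ grows, and therefore they have a common element $z/n$, with $z\in CH^iBG$ and $n$ prime to $p$.

The element $y=nx-\cl(z)$ of $\MUb^{2i}BG$ has zero rational cohomology class, so it is torsion by facts (2) and (3). Its $p$-primary component vanishes on every approximation, and is therefore zero.
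\end{proof}

\section{Groups defined by symbols}
\label{groups}

From now on, $p\geq 5$. Let $M$ be an $\F_p$-vector space spanned by 2-dimensional subspaces $M_1,\ldots,M_k$. Choose generators $\omega_i$ of the lines $\Lambda^2M_i\subset\Lambda^2M$, assume that they are linearly independent, and let $K$ be their span. Let $Q$ be the dual group of $M$, so that $M=H^1(Q,\F_p)$. Embed the dual of each $M_i$ in $PGL(p)$ as the image of the Heisenberg group. This embeds $Q$ in $PGL(p)^k$. Its inverse image $G_M$ in $GL(p)^k$ is a central extension
$$1\to T\to G_M\to Q\to 1,\qquad T=(\C^*)^k.$$

A $Q$-torsor over a field $F\supset\C$ amounts to a homomorphism $\varphi:M\to F^*/F^{*p}$. Call it \emph{admissible} if $(\varphi(u),\varphi(u'))_p=0$ whenever $u$ and $u'$ lie in the same $M_i$. The twist of $P=(\Proj^{p-1})^k$ by the torsor is the product of the Severi--Brauer varieties of these symbols. So admissibility means that this twist has a rational point, or equivalently that the torsor lifts to $G_M$.

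Let $Y_M$ be a smooth projective model of $P/Q$. It has dimension $k(p-1)$. It is unirational, hence simply connected \cite{Serre}. The $Q$-torsor $\C(P)/\C(Y_M)$ is admissible, since its twist of $P$ has a tautological point. If $W=(\C^p)^k$ is the given representation of $G_M$, there is an invariant rational map $W\dashrightarrow Y_M$.

\begin{example}
\label{examples}
Let $N=\F_{p^2}a\oplus\F_{p^2}b$, and choose $\lambda\in\F_{p^2}-\F_p$. Let $G_4$ be the group defined by the four planes
$$\F_{p^2}a,\quad \F_{p^2}b,\quad \F_{p^2}(a+b),\quad \F_{p^2}(a+\lambda b)$$
in $N$. Let $G_7$ be the group defined by seven planes in $N\oplus\F_pc\oplus\F_pd$: these four, and
$$\F_pb+\F_pc,\quad \F_pc+\F_pd,\quad \F_pd+\F_pb.$$
Write $Y_4$ and $Y_7$ for the corresponding varieties.

To check independence, write $N\otimes_{\F_p}\F_{p^2}=N_+\oplus N_-$, where $t\in\F_{p^2}^*$, acting through $N$, has the eigenvalues $t$ and $t^p$. Up to scalars, the first four $\omega_i$ are the elements
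$$\begin{pmatrix}1&0\\0&0\end{pmatrix},\quad
\begin{pmatrix}0&0\\0&1\end{pmatrix},\quad
\begin{pmatrix}1&1\\1&1\end{pmatrix},\quad
\begin{pmatrix}1&\lambda^p\\ \lambda&\lambda^{p+1}\end{pmatrix}$$
of $N_+\otimes N_-$. They form a basis of that space because $\lambda^p\neq\lambda$. The last three are independent modulo $\Lambda^2N$.
\end{example}

Recall that $H^*(Q,\F_p)=\Lambda^*M\otimes S^*(\beta M)$, and that $H^{>0}(Q,\Z)$ embeds in this ring as the image of the Bockstein. The central extension has a spectral sequence
\begin{equation}
\label{ss}
E_2=H^*(Q,\Z)\otimes\Z[h_1,\ldots,h_k]\Longrightarrow H^*(BG_M,\Z),
\end{equation}
where $h_i$ has degree 2 and, after rescaling $\omega_i$, we have $d_3h_i=\beta\omega_i$.

\begin{lemma}
\label{five}
The kernel of the map
$$\Lambda^2M\otimes\Lambda^2M\to H^6(Q,\Z),\qquad \omega\otimes\omega'\mapsto\beta\omega\cdot\beta\omega',$$
is the space of symmetric tensors. The map $H^5(Q,\Z)\to H^5(BG_M,\Z)$ is surjective.
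\end{lemma}

\begin{proof}
The product is skew-symmetric. It gives a map $\Lambda^2\Lambda^2M\to\Lambda^2M\otimes S^2M$ of representations of the algebraic group $GL(M)$. The source is zero if $\dim M\leq 2$. Otherwise it is the Schur module for the partition $(2,1,1)$, which is irreducible because $p>4$. The map is nonzero, since $\beta(xy)\beta(xz)$ contains the term $(\beta x)^2yz$. So it is injective.

We have $E_2^{1,4}=0$ and $E_2^{3,2}\cong\Lambda^2M\otimes K$. By the first statement, the kernel of $d_3$ on the latter group consists of the symmetric tensors in $K\otimes K$. These are spanned by the elements $d_3(h_ih_j)$. So only $E^{5,0}$ contributes to $H^5$.
\end{proof}

\section{Two unramified classes}
\label{unram}

Given an admissible torsor $\varphi$ for one of the groups in Example \ref{examples}, we also write $a,b,c,d$ for representatives in $F^*$ of the images of these vectors. Define
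$$\alpha(\varphi)=(a,b)_p\quad\text{for }G_4,\qquad I(\varphi)=(a,b,c,d)_{p^2}\quad\text{for }G_7.$$
The class $I(\varphi)$ does not depend on the representatives. Indeed, multiplying one of them by $f^p$ changes the symbol by the image under $\Z/p\to\Z/p^2$ of a mod $p$ symbol which contains at least two of $b,c,d$. Such a symbol is zero by admissibility.

\begin{proposition}
\label{unramified}
The classes $\alpha(\varphi)$ and $I(\varphi)$ have zero residue at every discrete valuation $\nu$ of $F$ which is trivial on $\C$.
\end{proposition}

\begin{proof}
We can assume that $F$ is complete. Let $w=\nu\circ\varphi:M\to\F_p$. Suppose that $w$ is nonzero on a plane $M_i$, and choose a basis $u,u'$ of $M_i$ with $w(u)=0$. Represent $\varphi(u)$ by a unit. The vanishing of the residue of $(\varphi(u),\varphi(u'))_p$ says that this unit is a $p$th power in the residue field, and hence in $F$. Thus $\varphi$ is trivial on $M_i\cap\ker w$.

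Suppose that $w$ is nonzero on $N$. We claim that $\varphi$ is trivial on all of $N\cap\ker w$. Write $N\cap\ker w=\psi^{-1}(\F_p)$ for a nonzero $\F_{p^2}$-linear map $\psi:N\to\F_{p^2}$. Each of our four $\F_{p^2}$-lines, other than $\ker\psi$, meets the affine plane $\psi^{-1}(1)$ in one point. By the first paragraph, $\varphi$ is trivial on these three or four points. If they lay on an affine $\F_p$-line, then the cross-ratio of the four lines would lie in $\F_p$, contrary to the choice of $\lambda$. So they span $N\cap\ker w$, which proves the claim. In particular, $\varphi(a)$ and $\varphi(b)$ are linearly dependent.

Likewise, for $G_7$, if $w$ is nonzero on one of $b,c,d$, then the first paragraph shows that two of $\varphi(b),\varphi(c),\varphi(d)$ are linearly dependent.

So if $w\neq 0$, two entries of our symbol can be represented by powers of one element $f$. The symbol then vanishes, because $(f,f)=(f,-1)=0$. If $w=0$, all entries can be represented by units, and the residue vanishes.
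\end{proof}

Let $\mathcal H^n(A)$ be the Zariski sheaf associated to $U\mapsto H^n(U,A)$. By Bloch and Ogus \cite{BO}, its sections on a smooth variety are the classes over the function field with no residues along divisors, and its stalks inject into the generic stalk. Thus we have classes
$$\alpha\in H^0(Y_4,\mathcal H^2(\Z/p)),\qquad I\in H^0(Y_7,\mathcal H^4(\Z/p^2)),$$
and similar classes on the approximations to $BG_4$ and $BG_7$.

\section{Nonvanishing over a $p$-adic field}
\label{padic}

Choose a field isomorphism $\C\cong\C_p$. Let $O\subset\C_p$ be the valuation ring, normalize the valuation by $v(p)=1$, and put $\epsilon=1/(p-1)$. Let $E$ be the completion of $\C_p(s_1,s_2,s_3,s_4)$ for the Gauss valuation, and let $R$ be its valuation ring. The series $\exp(\sigma)$ converges in $E$ when $v(\sigma)>\epsilon$. In particular, $1+x$ is a $p$th power when $v(x)>1+\epsilon$.

\begin{lemma}
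\label{vanish}
Let $\sigma,\sigma'\in E$ have valuation greater than $\epsilon$. Then $(\exp\sigma,\exp\sigma')_p=0$ if either $\sigma'\in O\sigma$ or $v(\sigma)+v(\sigma')>1+\epsilon$.
\end{lemma}

\begin{proof}
We can assume that $\sigma$ and $\sigma'$ are nonzero. In the first case, both exponentials agree with polynomials in $\sigma$ up to $p$th powers. So the symbol comes from the Brauer group of $\C_p(\sigma)$, which is zero by Tsen's theorem.

In the second case, write the exponentials as $1-x$ and $1-y$. Then $1-xy$ is a $p$th power. The Steinberg relation, applied to
$$\frac{1-x}{1-xy}+\frac{x(1-y)}{1-xy}=1,$$
gives $0=(1-x,x(1-y))_p=(1-x,1-y)_p$.
\end{proof}

\begin{lemma}
\label{cartier}
Let $t_1,\ldots,t_4\in O$ satisfy $v(t_i)>\epsilon$ and $\sum v(t_i)<m+1/p$. Then
$$(\exp t_1s_1,\ldots,\exp t_4s_4)_{p^m}\neq 0\quad\text{in }H^4(E,\Z/p^m).$$
\end{lemma}

\begin{proof}
The derivations $\partial/\partial s_i$ extend continuously to $E$ and preserve $R$. Every element of $E^*$ is a constant times a unit of $R$. So we have a homomorphism
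$$\dlog:K_4^M(E)\to R\,ds,\qquad \{f_1,\ldots,f_4\}\mapsto \frac{df_1}{f_1}\wedge\cdots\wedge\frac{df_4}{f_4},$$
where $ds=ds_1\wedge\cdots\wedge ds_4$. Our symbol maps to $t_1t_2t_3t_4\,ds$. If the Galois symbol vanishes, then the Milnor symbol is divisible by $p^m$. Hence $t=t_1t_2t_3t_4/p^m$ lies in $O$, and $t\,ds$ is a sum of logarithmic forms of units of $R$.

Put $A=O/p$ and $B=R/p$. Then $B$ is a localization of $A[s_1,\ldots,s_4]$, faithfully flat over $A$. The inverse Cartier operator is an isomorphism \cite[Theorem 7.2]{Katz}
$$C^{-1}:\Omega^4_{B/A}\otimes_{A,\mathrm{Frob}}A\to\Omega^4_{B/A}/d\Omega^3_{B/A}.$$
If $\omega$ is a sum of logarithmic forms, then $C^{-1}(\omega\otimes 1)$ is the class of $\omega$. The form $t\,ds$ is exact, so $t\,ds\otimes 1=ds\otimes t^p$ is zero. Thus $t^p=0$ in $A$. This says that $v(t)\geq 1/p$, contrary to the hypothesis.
\end{proof}

\begin{proposition}
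\label{nonzero}
If $X$ approximates $BG_7$, then $I\neq 0$ in $H^4(\C(X),\Q/\Z)$. If $X$ approximates $BG_4$, then $\alpha\times\alpha\neq 0$ in $H^4(\C(X\times X),\Q/\Z)$.
\end{proposition}

\begin{proof}
It suffices to prove nonvanishing with coefficients $\Z/p^2$ and $\Z/p$, respectively. Over each local ring of the variety, the class is given by a symbol of units. If it vanished generically, it would vanish over every local ring by Bloch--Ogus, and so at every field-valued point. By Hilbert's Theorem 90, every torsor under the group over $E$ is the fiber at an $E$-point of the approximation. So we need only find admissible torsors over $E$ on which the classes are nonzero.

Let $\eta$ be a small positive rational number. For $G_7$, choose $t_i\in O$ with
$$v(t_1)=\epsilon+\eta,\qquad v(t_2)=v(t_3)=v(t_4)=(1+\epsilon)/2+\eta.$$
For $x\in\F_{p^2}$, let $\tilde x$ be any lift to the Witt ring $W(\F_{p^2})\subset O$. Define
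$$\varphi(xa+yb)=\exp(\tilde xt_1s_1+\tilde yt_2s_2),\quad \varphi(c)=\exp(t_3s_3),\quad\varphi(d)=\exp(t_4s_4).$$
Changing a lift multiplies the value by a $p$th power, so $\varphi$ is a homomorphism to $E^*/E^{*p}$. It is admissible by Lemma \ref{vanish}: the first case applies to the four planes in $N$, and the second to the other three. Since $p\geq 5$ and $\eta$ is small,
$$\sum v(t_i)=\frac32+\frac{5}{2(p-1)}+4\eta<2+\frac1p.$$
So $I(\varphi)\neq 0$ by Lemma \ref{cartier}.

For $G_4$, take all $v(t_i)$ equal to $\epsilon+\eta$. Define one admissible torsor on $N$ by the formula above, and another by the same formula with the indices $3,4$ in place of $1,2$. Since $4\epsilon\leq 1$, Lemma \ref{cartier} with $m=1$ shows that the product of their classes $\alpha$ is nonzero.
\end{proof}

\section{Codimension 3: failure of injectivity}
\label{three}

For a smooth variety $X$, the norm residue theorem gives a natural exact sequence \cite[section 2]{Kahn}
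\begin{multline}
\label{kahn}
H^{5,3}(X,\Z)\to H^5_{\text{\rm et}}(X,\Z(3))\to H^0(X,\mathcal H^4(\Q/\Z))\\
\xrightarrow{\ \rho\ }CH^3X\to H^6_{\text{\rm et}}(X,\Z(3)).
\end{multline}
The composite of the Bockstein $H^4(X,\Q/\Z)\to H^5_{\text{et}}(X,\Z(3))$ with the second map is the restriction map. A cycle in the image of $\rho$ has zero class in $H^6(X,\Z/m)$ for all $m$, and hence in $H^6(X,\Z)$.

Applying $\rho$ to $I$ on the approximations to $BG_7$ gives an element $z\in CH^3BG_7$ which is killed by $p^2$. By naturality, it does not depend on the approximation.

\begin{theorem}
\label{kernel}
The element $z\in CH^3BG_7$ is nonzero, and $\cl(z)=0$ in $\MUb^6BG_7$.
\end{theorem}

\begin{proof}
Let $X=(V-S)/G_7$ be an approximation. We first show that every class in $H^4(X,\Q/\Z)$ vanishes generically. By Lemma \ref{five}, this group is generated by the images of $H^4(X,\Q)$ and $H^4(Q,\F_p)$. Rational classes vanish generically by fact (3). The classes in $\beta M$ vanish generically because they are Chern classes, and the classes in $K$ do so by admissibility. It remains to see that $\Lambda^4M=K\wedge\Lambda^2M$. For this, note that $M$ is the direct sum of three of our planes, namely $\F_{p^2}a$, $\F_{p^2}b$, and $\F_pc+\F_pd$. In a basis adapted to this sum, any exterior monomial of degree 4 contains both basis vectors of some summand.

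Next, the variety $X_T=(V-S)/T$ approximates $BT$, so the group $H^{5,3}(X_T,\Z)=CH^2X_T\otimes\C^*$ is divisible. Its transfer to $H^{5,3}(X,\Z)$ is a divisible subgroup which contains $|Q|\cdot H^{5,3}(X,\Z)$. The third group in \eqref{kahn} is torsion. So every element of $H^5_{\text{et}}(X,\Z(3))$ has a positive multiple in the image of this divisible subgroup. It is therefore the sum of an element from $H^{5,3}(X,\Z)$ and a torsion element. Torsion elements come from $H^4(X,\Q/\Z)$. By the first paragraph, the second map in \eqref{kahn} is zero. Hence $\rho$ is injective, and $z\neq 0$ by Proposition \ref{nonzero}.

We turn to cobordism. The class $I$ is also defined on $Y_7$, where it gives a homologically trivial cycle $z_Y=\rho(I)$ killed by $p^2$. Since $7(p-1)\leq p^2+p+2$, Lemma \ref{small} shows that $\cl(z_Y)=0$.

Now take approximations of the form $X=((V-S)\times W)/G_7$. There is a rational map $X\dashrightarrow Y_7$ under which the generic $Q$-torsors correspond. Resolve it by a projective birational morphism $\pi:X'\to X$ and a morphism $f:X'\to Y_7$, with $X'$ smooth. Then $\pi^*I=f^*I$, because the two classes agree generically. So $\pi^*z=f^*z_Y$, and
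$$\cl(z)=\cl(\pi_*\pi^*z)=\pi_*f^*\cl(z_Y)=0\quad\text{in }\MUb^6X.$$
This holds for arbitrarily large approximations, so $\cl(z)=0$ by fact (1).
\end{proof}

\section{Codimension $p+2$: failure of surjectivity}
\label{ptwo}

In this section $M=N$, and $K\subset\Lambda^2N$ is spanned by the four forms which define $G_4$. Multiplication by $t\in\F_{p^2}^*$ on $N$ multiplies each $\omega_i$ by $t^{p+1}\in\F_p^*$. A central extension of $Q$ by $T$ is determined by its commutator pairing. So $t$ is induced by an endomorphism of $G_4$ which is the $n$th power on $T$, for any integer $n$ representing $t^{p+1}$. This gives an action of $\F_{p^2}^*$ on the terms of \eqref{ss} of positive degree in $H^*(Q,\Z)$, compatible with the differentials between them.

Let $\mu\subset\F_{p^2}^*$ be the subgroup of order $p+1$. For $t\in\mu$ we can take $n=1$. The resulting automorphisms of $G_4$ form an extension of $\mu$ by a $p$-group, which splits. So $\mu$ acts on $G_4$, fixing $T$. By Example \ref{examples}, $\Lambda^2N=K\oplus K'$, where $t\in\mu$ acts trivially on $K$ and with eigenvalues $t^2,t^{-2}$ on $K'$. It acts trivially on $\Lambda^4N$. The idempotent
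$$e=\frac{1+[-1]}{2}-\frac{1}{p+1}\sum_{t\in\mu}[t]\ \in\Z_{(p)}[\mu]$$
kills the invariants of $\mu$ and the elements on which $[-1]$ acts by $-1$. It is the identity on $K'$.

\begin{lemma}
\label{weights}
Write $H^j=H^j(BG_4,\Z_{(p)})$.
\begin{enumerate}
\item[(a)] We have $eH^j=0$ for $j=0,1,2,5$, and $eH^3=H^3\cong\beta K'$. The group $eH^4$ is contained in the span of the products $\beta x\cdot\beta x'$ with $x,x'\in N$.
\item[(b)] The operation $D:H^3\to H^{2p+2}$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
In degrees $2,3,4,5$, the integral cohomology of $Q$ is
$$\beta N,\quad \beta\Lambda^2N,\quad S^2(\beta N)\oplus\beta\Lambda^3N,\quad \beta(\Lambda^2N\otimes\beta N)\oplus\beta\Lambda^4N.$$
The classes $h_i$ are fixed by $\mu$. Part (a) follows from \eqref{ss} and Lemma \ref{five}.

Up to a unit, $D\beta(xy)=(\beta x)^p\beta y-\beta x(\beta y)^p$. So $D\beta$ embeds $K'$ in $E_2^{2p+2,0}$. On its image, a scalar $t\in\F_p^*$ acts by $t^2$, and $\mu$ has no invariants. It suffices to show that no differential hits a nonzero class of this type.

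The possible sources are $E^{2p+1-2m,2m}$ for $1\leq m\leq p-1$. Their elements are sums of terms in
$$\Lambda^iN\otimes S^j(\beta N)\otimes S^m(h_1,\ldots,h_4),\qquad i\in\{1,3\},\quad i+2j+2m=2p+1.$$
A scalar acts on such a term with weight $i+j+2m=p+m+(i+1)/2$. This is $2$ modulo $p-1$ only if $(i,j,m)$ is $(3,1,p-2)$ or $(1,1,p-1)$. In the first case, the integral classes lie in $\beta\Lambda^4N\otimes S^{p-2}$, which is fixed by $\mu$. In the second case, the part with no $\mu$-invariants is $\beta K'\otimes S^{p-1}$, and there
$$d_3(\beta\omega\otimes g)=\pm\sum_n\beta\omega\cdot\beta\omega_n\otimes\frac{\partial g}{\partial h_n}.$$
This map is injective. Indeed, a form of degree $p-1$ is determined by its partial derivatives, and the product is injective on $K'\otimes K$ by Lemma \ref{five}. So this part does not survive to the page $E_{2p-1}$ on which it could hit the bottom row.
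\end{proof}

\begin{theorem}
\label{cokernel}
There is an element of $MU^{2p+4}B(G_4\times G_4)$ whose class in cohomology with coefficients $\Z_{(p)}$ does not come from $(CH^{p+2}B(G_4\times G_4))_{(p)}$.
\end{theorem}

\begin{proof}
We begin by constructing the element. The unramified class $\alpha$ lifts to a class $\alpha_Y\in H^2(Y_4,\Z/p)$ \cite{BO}. Since $8(p-1)\leq p^2+p+2$ for $p\geq 5$, Lemma \ref{small} applies to $Y_4\times Y_4$. It shows that $\partial\beta(\alpha_Y\times\alpha_Y)$ lifts to $BP^{2p+4}(Y_4\times Y_4)$. So some element of $MU^{2p+4}(Y_4\times Y_4)$ has $p$-local cohomology class equal to a unit multiple of $D\beta(\alpha_Y\times\alpha_Y)$.

Resolve the rational map $W\dashrightarrow Y_4$ equivariantly, by morphisms $\pi:W'\to W$ and $f:W'\to Y_4$. On Borel constructions, $\pi_*f^*$ maps the cobordism and cohomology of $Y_4$ to those of $BG_4$, and likewise for the squares. Put $\alpha'=\pi_*f^*\alpha_Y\in H^2(BG_4,\Z/p)$. We obtain an element of $MU^{2p+4}B(G_4\times G_4)$ whose class is a unit multiple of
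$$u=D\beta(\alpha'\times\alpha').$$
The class $\alpha'$ agrees generically with $ab\in\Lambda^2N$, so they differ by the class of a divisor. Hence they have the same Bockstein $\theta\in H^3$.

Let $X$ be an approximation to $BG_4$ made from a representation of $G_4\rtimes\mu$, so that $\mu$ acts on $X$. Suppose that $u$ is the class of a $p$-local cycle on $X\times X$. Lift the cycle to $Z\in\ell^{2p+4,p+2}(X\times X)$, and let $Z_0$ be the restriction of $Z$ to $X\times\{\text{point}\}$. The group $K_0(X\times X)$ is spanned by external products of representations. So $Z-Z_0\times 1$ vanishes in $L^{2p+4,p+2}(X\times U)$ for a small dense open set $U\subset X$. Multiplication by $v_1$ is injective on $\ell^{2j,j}$ for $j\leq 3$, because motivic cohomology vanishes in the negative weight $j-p+1$. Therefore $v_1(Z-Z_0\times 1)=0$ in $\ell^{6,3}(X\times U)$. Thus $Z-Z_0\times 1=\partial\xi$ for some $\xi\in H^{5,3}(X\times U,\Z_{(p)})$, and in cohomology
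\begin{equation}
\label{relation}
D(\beta(\alpha'\times\alpha')-\xi)=Z_0\times 1.
\end{equation}

Now let $U$ shrink. The ring $A^*=\varinjlim H^*(U,\Z_{(p)})$ is torsion-free by the norm residue theorem \cite[Th\'eor\`eme 3.1]{CTV}, and $A^*/p=H^*(\C(X),\Z/p)$ is generated in degree 1. So
$$\varinjlim H^*(X\times U,\Z_{(p)})=H^*(X,\Z_{(p)})\otimes A^*,$$
and $D$ acts on this ring as $D\otimes 1$. The class $\beta(\alpha'\times\alpha')$ becomes $\theta\otimes\tilde\alpha$, where $\tilde\alpha\in A^2$ lifts $\alpha$. By \eqref{relation} and Lemma \ref{weights}(b), the component of $\xi$ in $H^3\otimes A^2$ is $\theta\otimes\tilde\alpha$. Let $e$ act on the first factor. By Lemma \ref{weights}(a), the cohomology class of $e\xi$ has the form
$$\theta\otimes\tilde\alpha+\sum_j\beta x_j\cdot\beta x_j'\otimes g_j,\qquad x_j,x_j'\in N,\quad g_j\in A^1.$$
This is the Bockstein of
$$\gamma'=e\Bigl(ab\times\tilde\alpha+\sum_j x_j\beta x_j'\times g_j\Bigr),$$
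which we regard as a class with coefficients in $\Z/p\subset\Q_p/\Z_p$. Since $e(ab)\equiv ab$ modulo $K$, the class $\gamma'$ is generically equal to $\alpha\times\alpha$.

On the other hand, $e\xi$ is torsion in motivic cohomology. Indeed, $H^{5,3}(X\times U,\Q)$ injects into $H^{5,3}(X_T\times U,\Q)=H^{5,3}(BT\times U,\Q)$, on which $\mu$ acts trivially. So $e\xi$ is the Bockstein of a class $\gamma=e\gamma$ in $H^{4,3}(X\times U,\Q_p/\Z_p)$. This class vanishes generically, because $H^{4,3}$ of a field is zero. For small $U$, the classes $\gamma$ and $\gamma'$ have the same Bockstein in ordinary cohomology. Since $e$ kills $H^4(X\times U,\Q)$, they are equal. Thus $\alpha\times\alpha$ vanishes generically, which contradicts Proposition \ref{nonzero}.
\end{proof}

\section{Passage to a finite group}
\label{finite}

\begin{proof}[Proof of Theorem \ref{negative}]
Let $z$ and $u$ be as in sections \ref{three} and \ref{ptwo}, and localize everything at $p$. The modules $CH^3BG_7$ and $H^{2p+4}(B(G_4\times G_4),\Z_{(p)})$ are finitely generated. So we can choose $m$ such that $z$ is nonzero modulo $p^m$, and $u$ is not congruent modulo $p^m$ to the class of a cycle.

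Let $\Gamma=G_7\times G_4\times G_4\times\C^*$, and let $h$ be the first Chern class of the last factor. The Chow ring and the cohomology ring of $B\Gamma$ are polynomial rings in $h$ over those of $B(G_7\times G_4\times G_4)$. Also, $G_7$ and $G_4\times G_4$ are retracts of this product. So for every $j\geq 0$, the cycle $zh^j$ is nonzero modulo $p^m$, and $uh^j$ is not congruent modulo $p^m$ to the class of a cycle.

The fifteen determinants, together with the last factor, give a surjection $\chi:\Gamma\to(\C^*)^{16}$. Let $G$ be the kernel of $\chi^{p^m}$. It is a finite $p$-group of nilpotence class 2. The map $BG\to B\Gamma$ is a principal $(\C^*)^{16}$-bundle whose Chern classes are divisible by $p^m$. Therefore $CH^*B\Gamma\to CH^*BG$ is surjective, with kernel contained in $p^mCH^*B\Gamma$. By the Gysin sequences, $H^*(B\Gamma,\Z/p^m)$ injects into $H^*(BG,\Z/p^m)$.

It follows that $zh^j$ is nonzero in $CH^{3+j}BG$, while $\cl(zh^j)=0$ by Theorem \ref{kernel}. It also follows that $uh^j$ is not the class of a cycle on $BG$, although it comes from $(\MUb^{2(p+2+j)}BG)_{(p)}$ by the proof of Theorem \ref{cokernel}. So $\cl^{3+j}$ is not injective and $\cl^{p+2+j}$ is not surjective, for every $j\geq 0$.
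\end{proof}

\end{document}
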